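\documentclass{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\M{{\cal M}}
\def\LL{{\cal L}}
\newcommand{\stat}[2]{\medskip{\bf #1.} {\sl #2}\medskip}
\begin{document}

\begin{center}
{\bf On realization of minimal models by cosymplectic\\ and symplectic manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

A manifold $T$ of dimension $2n+1$ is called cosymplectic if it carries a closed 1-form $\eta$ and a closed 2-form $\omega$ such that $\eta\wedge\omega^n$ vanishes nowhere. In this case $\omega+\eta\wedge d\varphi$ is a symplectic form on $T\times S^1$. Li showed that the closed cosymplectic manifolds are exactly the mapping tori of symplectomorphisms of closed symplectic manifolds (\cite{Li}). The Kodaira--Thurston manifold (\cite{Th}) has the form $T\times S^1$ with $T$ the Heisenberg nilmanifold.

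Compact K\"ahler manifolds are formal (\cite{DGMS}), and so their minimal models are very special. McDuff found simply connected symplectic manifolds which are not K\"ahler (\cite{Mc}). Babenko and Taimanov found nonformal ones (\cite{BT}), and Fern\'andez and Mu\~noz did this in dimension eight (\cite{FM}). Bazzoni, Fern\'andez and Mu\~noz determined the dimensions and first Betti numbers of nonformal cosymplectic manifolds (\cite{BFM}).

Behind these examples stands a question which goes back to Thurston and to Lupton and Oprea (see \cite{LO}): does a symplectic form restrict the rational homotopy type of a closed manifold in any way other than by $[\omega]^n\ne0$? If one starts from an abstract algebra, then in dimensions divisible by four the intersection form imposes further conditions (\cite{Mi}). The closest general existence results known to us are Gompf's realization of all finitely presented fundamental groups (\cite{Go}) and the theorem of Fine and Panov that every closed oriented even-dimensional manifold is dominated by a symplectic one (\cite{FP}). Neither controls the whole cohomology.

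We answer this question completely for cosymplectic manifolds and minimal algebras of finite type, that is, for the models of nilpotent spaces of finite type. Everywhere $n\ge1$.

\stat{Theorem 1}{A minimal algebra $\M$ of finite type over $\Q$ is the minimal model of a closed connected cosymplectic $(2n+1)$-manifold if and only if $H^*(\M)$ satisfies Poincar\'e duality in dimension $2n+1$ and $\theta a^n\ne0$ for some $\theta\in H^1(\M)$ and $a\in H^2(\M)$.}

This settles the symplectic question for all such models with a circle factor. It does not settle it for simply connected manifolds, since our method needs a map to the circle.

\stat{Corollary 1}{A minimal algebra of finite type of the form $\M\otimes\Lambda(x)$, with $\deg x=1$ and $dx=0$, is the minimal model of a closed symplectic $(2n+2)$-manifold if and only if its cohomology satisfies Poincar\'e duality in dimension $2n+2$ and contains a class $w$ of degree two with $w^{n+1}\ne0$.}

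\stat{Corollary 2}{The Poincar\'e polynomials of closed connected cosymplectic $(2n+1)$-manifolds are exactly the polynomials $(1+t)\sum_{i=0}^{2n}p_it^i$ with nonnegative integers $p_i$ such that $p_0=1$, $p_i=p_{2n-i}$ and $p_{2i}\ge1$.}

All three statements follow from a theorem which allows any finitely presented fundamental group of the fibre. Let $B$ be a connected complex and $\theta\in H^1(B;\Z)$ a primitive class. Assume that the corresponding infinite cyclic cover $K$ is homotopy equivalent to a complex with finite skeleta. Let $a\in H^2(B;\Z)$ and $z\in H_{2n+1}(B;\Q)$ satisfy $\langle\theta a^n,z\rangle>0$. By {\it passing to a cover} we mean replacing $B=K/\Z$ by $K/N\Z$, the class $\theta$ by the corresponding primitive class, $a$ by its pullback, and $z$ by its transfer.

\stat{Theorem 2}{After passing to a cover there are a closed connected cosymplectic manifold $(T^{2n+1},\eta,\omega)$ and a map $f:T\to B$ such that $f^*\theta=[\eta]$, $f^*a=[\omega]$, and $f_*[T]$ is a positive multiple of $z$. The map $f$ induces isomorphisms on $H_i(\,\cdot\,;\Q)$ for $i\le n$, and on $\pi_1$ if $n\ge2$. If the cover satisfies rational Poincar\'e duality in dimension $2n+1$, then $f$ is a rational homology equivalence.}

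For instance, $B$ may be the mapping torus of any diffeomorphism of a closed connected $2n$-manifold which preserves an integral class $a$ with $a^n\ne0$ rationally. The manifold $T$ need not be nilpotent even when $B$ is.

The plan is as follows. We construct symplectic fibrations over the circle by induction on dimension, as hypersurfaces in manifolds with concave boundary. We then make the fibre agree with $K$ below the middle dimension. The excess middle homology is spanned by Lagrangian spheres, and Dehn twists along them remove it from the total space.

We use two $h$-principles.

(A) (Borman, Eliashberg and Murphy \cite[Theorems 1.1, 1.2]{BEM}.) An almost contact structure which is contact near a closed set is homotopic, relative to this set, to a contact structure overtwisted in its complement. If moreover an overtwisted disc is fixed in each component of the complement, the inclusion of contact structures into almost contact structures is a weak homotopy equivalence.

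(B) (Eliashberg and Murphy \cite[Theorem 1.1]{EM}, in the sutured form in which it is proved there, where $\partial_-$ and $\partial_+$ may meet along a corner.) Let a connected cobordism of dimension at least four have nonempty $\partial_\pm$. Let $\lambda$ be a Liouville form near its boundary, whose field enters through $\partial_-$ and leaves through $\partial_+$, and let $d\lambda$ extend to a nondegenerate 2-form. Assume that $\partial_-$ has an overtwisted component, and in dimension four that $\partial_+$ has one too. Then the relative homotopy class of this 2-form contains a Liouville cobordism structure which induces the same contact structures and is the given one near the corner.

A {\it family} is a smooth bundle over $S^1$ with compact fibres. Forms, contact structures and framings on a family are fibrewise. A family is {\it over $B$} if it has a map $f$ to $B$ for which $f^*\theta$ is the class of the projection. When we pass to a cover, we pull all families back.

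Let $L\to B$ be the line bundle with $c_1(L)=a$, let $E$ be its circle bundle, and let $\hat E$ be the induced circle bundle over $K$. An {\it $L$-structure} is a stable complex isomorphism of the vertical tangent bundle with an integral combination of the bundles $f^*L^i$, $i\in\Z$. Where $f$ is lifted to $E$, this is the same as a stable complex framing.

We consider two kinds of families over $B$. In both, the fibres are connected and symplectic, their fundamental groups map onto $\pi_1(K)$, and an $L$-structure is given.

In a {\it symplectic family} $T$ the fibres are closed and the symplectic class is $f^*a$. Its {\it class} is $f_*[T]$. Such a $T$ is cosymplectic: take a connection on $f^*L$ with the prescribed curvature on the fibres, and take its curvature on $T$.

In a {\it concave family} the symplectic form $\omega$ comes from a unitary connection with curvature $-2\pi i\omega$ on a positive power $\LL$ of $f^*L$. Near the boundary $\LL$ is trivialized so that $\nabla=d-2\pi i\lambda$, and the Liouville field of $\lambda$ points inward. Its {\it class} is the image under $f_*$ of the dual of the relative Chern class of $\LL$.

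\stat{Lemma 1}{A concave family with fibres $W$ of dimension $2q\ge4$ contains, after adding a collar, a symplectic family of hypersurfaces $X\subset W$ whose class is a positive multiple of the given one. The pair $(W,X)$ is $(q-1)$-connected, and the kernel of $H_{q-1}(X)\to H_{q-1}(W)$ is generated by Lagrangian spheres which are contractible in $W$.}

Geometrically, $X$ is a Donaldson hypersurface closed up by a page of a Giroux--Mohsen open book of the boundary (\cite{Do,Gi}).

{\it Proof.} Adding a piece of the symplectization, we write $\lambda=r\alpha$ on a collar $1/4\le r\le3$, and put $r=3$ on the rest of $W$. Choose a compatible $J$ which on the collar preserves $\xi=\ker\alpha\cap\ker dr$ and takes $r\partial_r$ to the Reeb field. For sections of $\LL^k$, norms and distances refer to the metric $k\omega(\cdot,J\cdot)$, and $k$ is large. Put
$$\sigma=\chi(r)\,e^{-2\pi k(r-1)},$$
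where $\chi=1$ for $r\le2$ and $\chi=0$ near $r=3$. For $r\le2$ we have $\nabla\sigma=-2\pi k(dr+ir\alpha)\sigma$. Thus $\bar\partial\sigma=0$ there, $\nabla\sigma$ vanishes on $\xi$, and $|\nabla\sigma|/|\sigma|$ has order $\sqrt k$. For $r\ge3/2$ the section $\sigma$ is exponentially small.

Call a section $s$ {\it $A$-bounded} if $|\nabla^js|\le A$ for $j\le2$ and $|\nabla^j\bar\partial s|\le Ak^{-1/2}$ for $j\le1$. Call it {\it $\delta$-transverse}, where $0<\delta<1$, if
\begin{equation}
|s|+|\nabla s|\ge\delta\ \mbox{ for } r\ge1/2,\qquad |s|+\bigl|\nabla s|_\xi\bigr|\ge\delta\ \mbox{ for } r=1.\label{1}
\end{equation}
For any $A$ and $\varepsilon$ there is $\delta$ such that, for large $k$, every $A$-bounded section becomes $\delta$-transverse after adding an $\varepsilon$-bounded one. For the first inequality this is the theorem of Donaldson and Auroux (\cite{Do,Au}), and for the second it is the theorem of Mohsen (\cite[\S2.2]{Mo}). Their proofs are local and use only bounds on the geometry, so they apply on $\{r\ge1/2\}$, uniformly in the fibre.

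Call a section $S$ {\it good} if $|\bar\partial S|<|\partial S|$ on its zero set. This zero set is then a symplectic hypersurface.

(a) {\it If $s$ is $A$-bounded and $\delta$-transverse, then $s'+\sigma$ is good wherever $s'$ is $\delta/10$-close to $s$ in $C^1$.}

There are no zeros with $r\le3/4$. At a zero with $|\nabla\sigma|>2A+2$ the claim is clear. At any other zero $|\sigma|=o(1)$, so $|s|\le\delta/10+o(1)$. If $|\nabla\sigma|\le\delta/10$, we use the first inequality of (\ref{1}). Otherwise $|r-1|=O(k^{-1}\log k)$, so the point is at distance $o(1)$ from $\{r=1\}$, and we use the second inequality together with $\nabla\sigma|_\xi=0$. In both cases the derivative has norm at least $7\delta/10-o(1)$, while its antilinear part has norm at most $\delta/10+o(1)$.

(b) {\it Local holomorphic form.} Let $e_x$ be Donaldson's peak section at $x$, with $|e_x(x)|=1$ and Gaussian decay. On a ball of any fixed radius about $x$ there are complex coordinates in which the metric, $J$, the connection and $e_x$ are $o(1)$-close to the flat model. For an $A$-bounded $s$, the function $s/e_x$ is $o(1)$-close in $C^1$ to a holomorphic one.

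If the ball lies in $\{r\le2\}$, we can make $\sigma/e_x$ exactly holomorphic. Indeed, $k^{-1/2}\log(\sigma/e_x)$ is, up to a constant, $o(1)$-close in $C^2$ to a complex linear function with norm bounded below, and we take it as one of the coordinates. In the other balls $\sigma$ is negligible. So after a change which is $o(1)$ in $C^1$, the section $s+\sigma$ has on the ball the form $Fe_x$ with $F$ holomorphic. Such a section is good exactly where $F$ vanishes transversally.

(c) {\it If $s$ and $s'$ are $A$-bounded and $\delta$-transverse, then $s+\sigma$ and $s'+\sigma$ are joined by a path of good sections.}

For a bounded measurable section $u$ put $Pu=\int\langle u(y),e_y(y)\rangle e_y\,dy$. This section is $C\sup|u|$-bounded for a constant $C$, and has Gaussian decay away from the support of $u$. If $u$ is $2A$-bounded, then $Pu=u+o(1)$ in $C^1$ on $\{r\ge1/2\}$. This follows by compactness from the reproducing formula for bounded holomorphic sections in the flat model.

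Let $D$ be a large number. Divide $W$ into the Voronoi cells of a maximal $D$-separated set. Colour the cells so that cells of one colour are more than $D$ apart. For large $k$ this requires a number $m$ of colours which does not depend on $D$. Let $U_c$ be the union of the cells of colour $c$, and put $b_c=P(1_{U_c}(s'-s))$. Define
$$s_1=s,\qquad s_{c+1}=s_c+b_c+t_c\qquad(c=1,\dots,m).$$
Here $\delta_1=\delta$, and $t_c$ is a $\delta_c/100m$-bounded section which makes $s_{c+1}$ a $\delta_{c+1}$-transverse section, with $\delta_{c+1}\le\delta_c$. The numbers $\delta_c$ do not depend on $D$. We can therefore fix $D$ so large that $b_c+t_c$ has $C^1$-norm at most $\delta_c/50$ outside the $D/4$-neighbourhood of $U_c$. The section $s_{m+1}$ is $\delta/10$-close to $s'$, so by (a) it suffices to join $s_c+\sigma$ to $s_{c+1}+\sigma$.

Consider $s_c+\sigma+\zeta(b_c+t_c)$ for complex $\zeta$ with $|\zeta|<2$. By (a) these sections are good outside the $D/4$-neighbourhood of $U_c$, and everywhere for $\zeta=0,1$. This persists under $o(1)$-changes. So by (b) we may assume that they have the form $(F+\zeta H)e_x$, with $F$ and $H$ holomorphic, on the $D/3$-neighbourhood of each cell of colour $c$. The pairs $(y,\zeta)$ for which $y$ is a singular zero of $F+\zeta H$ form an analytic set which is proper over the disc $|\zeta|<2$. Its image is analytic and misses $0$ and $1$, so it is discrete. A path from $0$ to $1$ which avoids these images for all the cells proves (c).

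Now fix a large $k$. Every fibre has a bounded transverse section, and it extends to nearby fibres with slightly worse constants. Cover $S^1$ by finitely many such arcs and use (c) at the junctions. Since goodness is an open condition, we obtain a section over the whole family which is good on each fibre. Its zero set has $k$ times the given class. Its normal bundle is $\LL^k$, so it inherits an $L$-structure. It remains to study a fibre $X=\{s+\sigma=0\}$ with $s$ bounded and transverse.

(d) Put $W_0=\{|\sigma|\le A+1\}$. This is a deformation retract of $W$ which contains $X$. We claim that for every $R$ there is $R'$ with the following property for large $k$. Let $x\in W_0$, and let $g$ map $D^i$ into the ball $B(x,R)$ and $\partial D^i$ into $X$. If $i<q$, then $g$ is homotopic into $X$, relative to the boundary, within $B(x,R')$. If $i=q$, then $g|_{\partial D^i}$ is homologous in $X$ to a combination of Lagrangian spheres contractible in $W$.

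Apply (b) on a ball $B(x,R_2)$, with $R_2$ to be chosen. This moves $X$ by an isotopy through symplectic hypersurfaces, whose size is $o(1)$ by the estimates in (a). Retract $g$ into $W_0$; its image then lies in a ball of radius $R_1=R_1(R)$. On this image $|F|<\tau$ for a constant $\tau=\tau(A,R_1)$. Choose $R_2>R_1$ so that $\tau e_x$, cut off to vanish outside $B(x,2R_2)$, has $C^1$-norm at most $\delta/20$ outside $B(x,R_2/2)$. We keep $e_x$ unchanged on $B(x,R_2)$. Take a closed ball $U$ of radius about $3R_2$ with boundary transverse to $X$, and put
$${\cal X}=\{(y,\zeta):\ y\in U,\ |\zeta|\le\tau,\ (s+\sigma)(y)=\zeta e_x(y)\}.$$
By (a), the projection to $\zeta$ is singular only at critical points of $F$ in $B(x,R_2/2)$, and it is a product near $\partial U$. After a small perturbation of $F$ it is a Lefschetz fibration with symplectic fibres. Hence ${\cal X}$ is obtained from $X\cap U$, up to homotopy, by attaching $q$-cells along vanishing cycles.

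These cycles are Lagrangian spheres (\cite{Se}). To apply the usual construction, note that $\omega$ tames the complex structure of the chart, and deform it through taming forms to be K\"ahler near the critical points, without changing it on $X$. Since $g$ lifts to ${\cal X}$ by $y\mapsto(y,F(y))$, the claim follows.

Finally, take a map into $(W_0,X)$ of a finite simplicial pair of dimension at most $q$, subdivided into simplices of diameter less than $1$. By the claim we deform its $(q-1)$-skeleton into $X$, one dimension at a time, by homotopies whose size is bounded independently of $k$. This gives the connectivity. Each $q$-simplex now satisfies the hypothesis of the claim, which gives the assertion on the kernel. \hfill$\Box$

\medskip
The next lemma is topological. Its proof is modelled on Kreck's proof of the stable classification theorem (\cite{Kr}).

\stat{Lemma 2}{Let $G\to S^1$ be a fibration whose fibre $\hat G$ is connected and has finite skeleta up to homotopy. Let $V_0\to G$ be a compact stably framed manifold of dimension $2q+1\ge3$ whose boundary is a family. Then $V_0$ is framed bordant over $G$, relative to the boundary, to a family whose fibre maps $q$-connectedly to $\hat G$.}

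{\it Proof.} Let $F_0\subset V_0$ be the preimage of a regular point of $S^1$. Framed surgery below the middle dimension changes it into a manifold $F$ which maps $q$-connectedly to $\hat G$ (\cite[Theorem 1.2]{Wa}). Cut $V_0$ along $F_0$ and attach the trace of this surgery to both sides. We get a bordism $U$ from $F$ to $F$, whose ends glue to a manifold bordant to $V_0$. By surgery in the interior we make $U\to\hat G$ also $q$-connected.

Then $U$ is $(q-1)$-connected relative to either end, and handle trading leaves only handles of indices $q$ and $q+1$ (\cite{Wa2}; for $q=1$ this is elementary). So $U=P_0\cup P_1$, where each $P_i$ is a collar of $F$ with $q$-handles. The Euler characteristic shows that both have the same number $l$ of handles.

The attaching $(q-1)$-spheres are contractible in $F$. Since $\pi_q(F)\to\pi_q(\hat G)$ is onto, we can choose the contractions so that the resulting $q$-spheres are contractible in $\hat G$. By general position the contractions give an isotopy to a trivial link. Thus $P_i$ is a boundary connected sum of $F\times I$ with $l$ disc bundles over $S^q$. These bundles are stably trivial of rank $q+1$, and hence trivial. Since $\pi_q(SO(q+1))\to\pi_q(SO)$ is onto, we can trivialize them so that their stable framings are standard.

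This identifies $P_0$ and $P_1$ with one framed manifold $P$ over $G$. The manifold obtained by gluing the ends of $U$ is the double $P\cup_FP$, with its two remaining copies of $F'=F\#l(S^q\times S^q)$ glued by a diffeomorphism. The bordism $P\times I$ replaces the double by $F'\times I$. The result is a mapping torus with fibre $F'$, and $F'\to P\to\hat G$ is $q$-connected. \hfill$\Box$

\medskip
We need a version of (B) for families. Let $V$ be a framed family of connected cobordisms of dimension $2q\ge4$ between closed manifolds. Let a contact form be given on $\partial_+V$, and let the framing near $\partial_+V$ be a complex framing of the symplectization. A {\it column} is a subfamily $D^{2q-1}\times[0,1]\times S^1$ running from $\partial_+V$ to $\partial_-V$, whose top is a fixed overtwisted ball, and on which the framing does not depend on the last two coordinates.

\stat{Lemma 3}{Suppose that $V$ has disjoint columns which together meet every boundary component of the fibre. Then, after passing to a cover, $V$ is a family of Liouville cobordisms with the given form on $\partial_+V$. The columns are pieces of symplectizations, and the framing is homotopic to a complex one relative to $\partial_+V$ and the columns.}

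{\it Proof.} We first find a fibrewise Morse function without local extrema which is the height on the columns. Take such a function on one fibre. It is joined to its image under the monodromy by a generic path without local extrema (\cite[\S4]{GK}). Move the births to the beginning of the path and the deaths to the end (\cite{Ce}). The middle part of the path consists of Morse functions. Its ends are the original function and its image, each with some trivial pairs of critical points added. Counting critical points shows that the numbers of pairs of each type agree. By the uniqueness of births (\cite{Ce}), the middle part closes up to a fibrewise Morse function.

Order the critical values by index in every fibre. Pass to a cover in which the critical circles are sections with trivial ascending and descending bundles.

We regard the handles as attached from the top down. The circle is divided into arcs over which the order of the handles is constant and the attaching maps vary by isotopy. At each dividing point two handles of the same index are attached to the same level. Because of the ordering, every component of the complement of an attaching region in its level meets a column: the first handles only join components of $\partial_+V$, the last ones, read upward, only join components of $\partial_-V$, and the others have attaching spheres of codimension at least two.

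By (A) and (B), the standard handle of each index $1,\dots,2q-1$ carries a structure of a sutured Liouville cobordism. Fix one. Since $SO(2q)/U(q)$ is simply connected, the framing along each critical circle can be deformed into a complex framing of this handle. Once the level above a handle is contact, its attaching map thus becomes a formal contact embedding which misses the columns.

Such formal embeddings can be deformed into contact embeddings, also over an arc relative to its ends. This is the parametric form of \cite[Corollary 1.4]{BEM}. Namely, by (A) the contact structure of the attaching region extends over the level in the given formal class, by (A) again the extension is homotopic to the existing structure, and Gray's theorem gives the isotopy. In both steps the columns supply the fixed overtwisted discs.

We perform these deformations first at the dividing points and then over the arcs, one level at a time. Each handle is attached after multiplying its form by a small constant and inserting a piece of the symplectization. These choices form contractible sets, so they can be made smoothly around the circle. We have changed the attaching maps only by isotopies, so the resulting family is $V$. \hfill$\Box$

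\medskip
Say that a concave family with $\LL=f^*L$ has {\it spherical ends} if near each boundary component it is the product of $S^1$ with a collar in the symplectization of a contact sphere, and the following holds there. The trivialization comes from a lift of $f$ to $E$ which is constant on the fibres. The $L$-structure is given by a framing which does not depend on the point of $S^1$ and which extends over the ball as a stable real framing. Filling the ends with balls gives a closed manifold over $B$, which we call the {\it closure}.

\stat{Lemma 4}{If a concave family of fibre dimension $2m\ge4$ has spherical ends and closure $M$, then there is a concave family of fibre dimension $2m+2$ with class $f_*[M]$.}

As we recall, an induction along divisors through a conical point was proposed in an early preprint version of \cite{EM}. No statement from that version is used here.

{\it Proof.} Let a line bundle have curvature $-2\pi i\omega$. On its circle bundle the tautological trivialization gives $\nabla=d-2\pi i\alpha$, where $\alpha$ is a contact form. The disc bundle $\{0\le\rho\le1/2\}$ has the connection and the symplectic form
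\begin{equation}
d-2\pi i(1-\rho)\alpha,\qquad d\bigl((1-\rho)\alpha\bigr).\label{2}
\end{equation}
Both extend over the zero section $\rho=0$, and the face $\rho=1/2$ is concave. We apply this to $\LL^k$ over the given family. What has to be done is to close the disc bundle over each end.

Let $(Y^{2m-1},\lambda)$ be the contact sphere of an end. On $\R_+\times Y\times\C$, with coordinates $s>0$, $\rho\ge0$ and $\varphi\in\R/\Z$, consider two primitives of one symplectic form:
$$\lambda_0=s\lambda+\rho\,d\varphi,\qquad \lambda_c=\lambda_0-c\,d\varphi=s(\lambda-u\,d\varphi),\qquad u=(c-\rho)/s.$$
Over the end, (\ref{2}) is the tube $\{\rho\le c/2\}$ with the form $\lambda_c/c$. As $k$ grows, the end, prolonged inward, contains an arbitrarily large part of this tube. So it suffices to construct one model, independent of the point of $S^1$, which agrees with the tube for large $s$ and is compact elsewhere. We need the following properties. The boundary is concave. The product framing of the tube extends to a complex framing. The form $\lambda_0$ extends to a global primitive. Near each boundary component, this primitive differs from an inward Liouville form by $c\,d\varphi$ for some circle-valued function $\varphi$. The last two properties provide the connection on the trivial bundle and its trivialization near the boundary.

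First we make a piece which does not depend on $c$. Let $Q=D^{2m+1}\times S^1$, and divide its boundary into four consecutive parts
$$P'=D^{2m}\times S^1,\quad I'=Y\times S^1\times[-1,2],\quad T'=Y\times S^1\times[1,2],\quad O=D^{2m}\times S^1.$$
The last coordinate on $I'$ and $T'$ is $u$. The corners are at $u=-1$ between $P'$ and $I'$, at $u=2$ between $I'$ and $T'$, and at $u=1$ between $T'$ and $O$. Put $\partial_-Q=I'\cup O$ and $\partial_+Q=T'\cup P'$, and give $I'$ and $T'$ the contact structure $\ker(\lambda-u\,d\varphi)$.

The product framing near $I'\cup T'$ extends over $Q$, because the framing of $\R_+\times Y$ stably extends over the ball. By (A) we extend the contact structures to overtwisted ones on $O$ and $P'$, and by (B) we make $Q$ a Liouville cobordism. Rescale it and add pieces of symplectizations. For a sufficiently large $c$, which we now fix, this makes its form equal to $\lambda-u\,d\varphi$ on $I'$ and to $(c/2u)(\lambda-u\,d\varphi)$ on $T'$. The corners become sides tangent to the Liouville field.

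Next, embed $Y\times\{v\le c+3\}$ in $S^{2m+1}$ as a neighbourhood of the standard sphere, where $v=\rho/s$. The framing extends for the same reason as before. By (A) the form $\lambda+v\,d\varphi$ extends to a contact form $\beta$ in this formal class. Extend $\varphi$ to $S^{2m+1}\setminus Y$. The forms $\lambda_0=s\beta$ and $\lambda_c$ are now defined on the symplectization of $\beta$, the second away from $Y$.

Let $h$ be a function on $S^{2m+1}$ which equals $1$ for $v\le c+1$, is a nondecreasing function of $v$ up to $v=c+2$, and is a large constant elsewhere. Then $h\beta-c\,d\varphi$ is a positive contact form away from $Y$. In the neighbourhood of $Y$ this holds because $v-c/h$ increases, and outside it because $h$ is large. In the symplectization take the set
$$\{h/2\le s\le h\}\ \cup\ \{s\ge1,\ \rho\le c/2\}\ \cup\ \{s\ge1,\ u\ge2\}.$$
Glue $Q$ to it along $I'\subset\{s=1\}$, along the side $u=2$, and along $T'\subset\{\rho=c/2\}$. The form of $Q$ matches $\lambda_c$.

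After rounding the corners there are three boundary components. The hypersurface $s=h/2$ is concave for $\lambda_0$. The union of $O$ with the rest of the face $\rho=c/2$ is concave for $\lambda_c$. The union $P$ of $P'$ with the rest of the graph $s=h$ is closed and convex for $\lambda_c$. The function $\varphi$ extends over $Q$, and hence so does $\lambda_0$.

It remains to remove $P$. For a closed connected contact manifold $P$ of dimension $2m+1$ with framed symplectization, join by a tube the upper side of a collar of $P$ to the inner side of a collar of the round sphere in $\C^{m+1}$. The result $Z(P)$ is framed and is homotopy equivalent to $P\vee S^{2m+1}$. By (A) and (B) it is a Liouville cobordism from the union of $P$ and an overtwisted manifold to a round sphere. Attach $Z(P)$ to our $P$ and extend $\varphi$ over it. The only convex boundary is now a round sphere of some radius $R$.

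The tube $\{s>c,\ \rho<c/2\}$ contains infinitely many disjoint Darboux balls of some fixed radius $\varepsilon$. Take $Z(S^*T^{m+1})$, scaled so that its round sphere has radius $\varepsilon$. It contains the product of $T^{m+1}$ with a small cube in the cotangent fibre. Its cover corresponding to $\nu\Z^{m+1}$ therefore contains a product of annuli of areas proportional to $\nu$. For large $\nu$ it contains a ball of radius greater than $R$. (Unwrapping of this kind is familiar from embedding constructions of Polterovich and Guth, see \cite{Gu}.)

Remove a ball of radius $R$ from this cover and glue in the convex sphere of $Z(P)$. Then remove $\nu^{m+1}$ balls of radius $\varepsilon$ from the tube and glue in the convex spheres of the cover. No convex boundary remains. The gluings are made along boundaries of Darboux balls, so the framings and the primitives fit together. This is the required model.

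Insert it at each end, with $f$ constant on each of its fibres. The relative Chern class is dual to a cycle which coincides with the zero section outside the models. On the models $f$ factors through circles. Hence the class of the new family is $f_*[M]$. \hfill$\Box$

\medskip
We need one more construction. Let $T$ be a symplectic family of fibre dimension $2q-2\ge2$. The disc bundle (\ref{2}) of $f^*L$ is a concave family with the same class. On its boundary $f$ lifts to $E$, so the $L$-structure gives a stable complex framing there. This comes from an actual framing, because the total space of the boundary has dimension $2q$ and $U/U(q)$ is $2q$-connected.

Choose finitely many disjoint sections of the boundary whose classes generate $H_1(E)$. This is possible since its fibres are connected and their fundamental groups map onto $\pi_1(\hat E)$. Along each section choose a family of Darboux balls on which the framing is constant, and deform the lift of $f$ to be constant on each ball.

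In the ball take a Legendrian sphere which is regularly homotopic to the standard unknot and is loose, or for $q=2$ is stabilized once with each sign. Contact $(+1)$-surgery on it is overtwisted (\cite{CMP,Oz}). This surgery is the negative end of a Weinstein cobordism with one $q$-handle, which we attach to the boundary. The framing extends over the handle because of the regular homotopy.

Denote the resulting concave family by $N(T)$. Its boundary is framed, is mapped to $E$, and has constant overtwisted balls along sections which generate $H_1(E)$.

\stat{Lemma 5}{After passing to a cover, for each $j=1,\dots,n$ there is a symplectic family of fibre dimension $2j$ whose class is a positive multiple of $a^{n-j}\cap z$.}

{\it Proof.} We use the fact that rational framed bordism is rational homology.

Let $j=1$. By Lemma 2 with $G=B$, a positive multiple of $a^{n-1}\cap z$ is represented by a family of closed connected surfaces whose fundamental groups map onto $\pi_1(K)$. The degree of $f^*a$ on the fibre is positive. Let $H$ be the tensor product of the vertical tangent bundle with $f^*L^l$, where $l$ is so large that $H$ has positive degree on the fibre. The dual of $2c_1(H)$ is represented by a knot positively transverse to the fibres. The double cover branched along it, defined by $H$, has vertical tangent bundle $f^*L^{-l}$. With suitable area forms it is a symplectic family.

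Let $T$ be given for some $j<n$. Put $q=j+1$ and $y=a^{n-j-1}\cap z$. Consider the Gysin sequence with rational coefficients
$$H_{2q+1}(E)\to H_{2q+1}(B)\stackrel{a\cap}{\longrightarrow}H_{2q-1}(B)\to H_{2q}(E).$$
The last map takes $f_*[T]$ to the class of $\partial N(T)$, which is therefore zero. So some number $d$ of copies of $\partial N(T)$ bound a stably framed manifold $V$ over $E$. The union $M$ of $V$ with $d$ copies of $N(T)$ satisfies $a\cap f_*[M]=d\,f_*[T]$. Hence $f_*[M]$ differs from a positive multiple of $y$ by a class coming from $E$. Taking more copies and adding to $V$ a closed framed manifold over $E$, we remove this difference. By Lemma 2 we may assume that $V$ is a family with connected fibres and that $H_1(V)=H_1(E)$.

Push all the sections carrying overtwisted balls into the interior of $V$, and remove tubular neighbourhoods of them. We obtain a family of cobordisms whose negative boundary consists of spheres, each joined to an overtwisted ball by a column.

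We claim that the stable framing comes from a framing which extends the given one on the top and the columns. Let $\Gamma$ be the union of the sections. The space $SO/SO(2q)$ is $(2q-1)$-connected, with $\pi_{2q}=\Z$. By duality the obstructions lie in $H_1(V,\Gamma;\Z)$ and in $H_0(V,\Gamma;\pi_{2q+1})=0$. The framing is given on all of $\partial V$, so the first obstruction comes from $H_1(V)$. It vanishes because $\Gamma$ generates $H_1(V)$.

On each negative sphere we now have a loop of framings, constant on the foot of the column. It defines an element of the finite group $\pi_{2q}(SO(2q))$, and after passing to a cover we may assume it constant. Apply Lemma 3. By (A) and Gray's theorem, the loop of framed contact structures on each negative sphere can be made constant. Adding a piece of the symplectization makes the contact form constant too.

Together with the copies of $N(T)$ this is a concave family with spherical ends and closure $M$. The connection on the cobordism is given by its Liouville form, in the trivialization defined by the map to $E$. Lemmas 4 and 1 now give the family for $j+1$. \hfill$\Box$

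\medskip
{\it Proof of Theorem 2.} Let $T$, with fibre $X$, be the family of Lemma 5 for $j=n$, and put $q=n+1$. We first improve the map $X\to K$.

Remove from $\partial N(T)\times[0,1]$ the column over one overtwisted ball. Apply Lemma 2 with $G=E$ to the rest, and put the column back. We get a family of cobordisms whose fibres map $q$-connectedly to $\hat E$. The negative boundary is connected and carries the first homology. So the obstruction groups considered above vanish, and the stable framing comes from a framing. By Lemma 3, after passing to a cover, we can attach this family to $N(T)$. We obtain a concave family with the same class as $T$.

Its fibre $W$ is the union of a disc bundle over $X$ and an exact part $W'$ mapped to $\hat E$. Up to homotopy, $W'$ is obtained from the fibre of the cobordism by adding $q$-cells, so $H_i(\hat E,W')=0$ for $i\le n+1$. Comparing the two disc bundles by the Thom isomorphism gives an exact sequence
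$$H_i(\hat E,W')\to H_i(K,W)\to H_{i-2}(K,X).$$
Suppose that $H_i(K,X)=0$ for $i\le c$, which is true for $c=1$. Then $H_i(K,W)=0$ for $i\le\min(c+2,n+1)$. The hypersurface $X'\subset W$ of Lemma 1 therefore satisfies $H_i(K,X')=0$ for $i\le\min(c+2,n)$.

Repeat this step until $c=n$, and then once more. Denote the result again by $T$ and $X$. In the last step $H_n(W)\to H_n(K)$ is injective. So by Lemma 1 the kernel of $H_n(X)\to H_n(K)$ is generated by Lagrangian spheres on which $f$ is null-homotopic. If $n\ge2$, then $\pi_1(X)=\pi_1(W)$. By van Kampen's theorem this is the quotient of $\pi_1(\hat E)$ by the class of the circle, that is, $\pi_1(K)$.

From now on coefficients are rational. The Wang sequence of the pair shows that $H_i(B,T)=0$ for $i\le n$ and that $H_{n+1}(K,X)\to H_{n+1}(B,T)$ is onto. Hence the kernel of $H_n(T)\to H_n(B)$ is spanned by the same spheres.

Suppose that one of them, $\Lambda$, is nonzero in $H_n(T)$. Let $\psi$ be the monodromy on $H_n(X)$. Then $\Lambda$ does not lie in ${\rm Im}(\psi-1)={\rm Ker}(\psi-1)^\perp$, so some $\psi$-invariant class $x$ has $x\cdot\Lambda\ne0$. Deform $f$ to be constant near $\Lambda$. Cut $T$ along $X$ and reglue it by the symplectic Dehn twist $\tau$ along $\Lambda$ (\cite{Se}). This is a symplectic form of the odd-dimensional surgery of Kervaire and Milnor (\cite{KM}).

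The new manifold is again cosymplectic and maps to $B$, with the same class and the same map of the fibre. The twist acts trivially on $H_{n-1}(X)$, and on $H_n(X)$ we have
$$(\tau\psi-1)v=(\psi-1)v\pm(\psi v\cdot\Lambda)\Lambda.$$
Taking $v=x$, we see that ${\rm Im}(\tau\psi-1)={\rm Im}(\psi-1)\oplus\Q\Lambda$. By the Wang sequence $b_n(T)$ drops by one. After finitely many twists $f_*$ is an isomorphism in degrees $i\le n$.

If $B$ satisfies Poincar\'e duality in dimension $2n+1$, then $f_*$ is onto in all degrees, since $f$ has nonzero degree. By duality all the Betti numbers of $T$ and $B$ agree. So $f_*$ is an isomorphism. \hfill$\Box$

\medskip
{\it Proof of Theorem 1.} The conditions are necessary, since $[\eta]$ and $[\omega]$ can be approximated by rational classes. Conversely, $\M$ is the minimal model of a nilpotent complex $B$ with finitely generated homotopy groups (\cite{Su}). Rescale $\theta$ to be integral and primitive and $a$ to be integral. The cover $K$ is nilpotent with finitely generated homotopy groups, so it has finite skeleta up to homotopy. The finite covers of $B$ are rationally equivalent to $B$. Theorem 2 thus gives a rational homology equivalence $T\to B$, and $\M$ is the minimal model of $T$. \hfill$\Box$

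\medskip
{\it Proof of Corollary 1.} Only sufficiency needs proof. The algebra $H^*(\M)$ satisfies Poincar\'e duality in dimension $2n+1$. If $w=a+\theta x$, then $w^{n+1}=(n+1)a^n\theta x$, so $\theta a^n\ne0$. Take $T$ from Theorem 1 and form $T\times S^1$. \hfill$\Box$

\medskip
{\it Proof of Corollary 2.} For the mapping torus of a symplectomorphism of a closed connected $X$, let $p_i$ be the dimension of the invariant part of $H^i(X;\Q)$. The Wang sequence, Poincar\'e duality and the powers of the symplectic class give the stated conditions.

Conversely, a connected sum $K$ of $\C P^n$ with products $S^i\times S^{2n-i}$ has Betti numbers $p_i$, except that the middle one may have to be $p_n-1$. If it is $p_n$, put $B=K\times S^1$.

Suppose that it is $p_n-1$. For even $n$, add to $K$ a sphere $S^n$, add its Whitehead square to the attaching map of the top cell, and again put $B=K\times S^1$. For odd $n$, add a summand $S^n\times S^n$. Take on it the diffeomorphism $(x,y)\mapsto(x,\varrho_x\varrho_{x_0}y)$, where $\varrho_x$ is the reflection in $x^\perp$, and isotope it to fix a ball. Let $B$ be the mapping torus of its extension by the identity. Every nonzero power of this diffeomorphism has a one-dimensional invariant subspace in $H_n(S^n\times S^n;\Q)$.

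In each case all the finite cyclic covers of $B$ satisfy rational Poincar\'e duality and have the required Poincar\'e polynomial. Theorem 2 applies with $a$ pulled back from $\C P^n$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Au} D. Auroux, Asymptotically holomorphic families of symplectic submanifolds, Geom. Funct. Anal. 7 (1997).

\bibitem{BT} I. K. Babenko and I. A. Taimanov, On existence of nonformal simply connected symplectic manifolds, Russian Math. Surveys 53 (1998).

\bibitem{BFM} G. Bazzoni, M. Fern\'andez and V. Mu\~noz, Non-formal co-symplectic manifolds, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, Acta Math. 215 (2015).

\bibitem{CMP} R. Casals, E. Murphy and F. Presas, Geometric criteria for overtwistedness, J. Amer. Math. Soc. 32 (2019).

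\bibitem{Ce} J. Cerf, La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie, Publ. Math. IH\'ES 39 (1970).

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, Real homotopy theory of K\"ahler manifolds, Invent. Math. 29 (1975).

\bibitem{Do} S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, J. Differential Geom. 44 (1996).

\bibitem{EM} Y. Eliashberg and E. Murphy, Making cobordisms symplectic, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem{FM} M. Fern\'andez and V. Mu\~noz, An 8-dimensional nonformal, simply connected, symplectic manifold, Ann. of Math. 167 (2008).

\bibitem{FP} J. Fine and D. Panov, Symplectic domination, arXiv:1905.05671.

\bibitem{GK} D. T. Gay and R. Kirby, Indefinite Morse 2-functions; broken fibrations and generalizations, Geom. Topol. 19 (2015).

\bibitem{Gi} E. Giroux, G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures, Proc. ICM (Beijing, 2002), vol. II.

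\bibitem{Go} R. E. Gompf, A new construction of symplectic manifolds, Ann. of Math. 142 (1995).

\bibitem{Gu} L. Guth, Symplectic embeddings of polydisks, Invent. Math. 172 (2008).

\bibitem{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, Ann. of Math. 77 (1963).

\bibitem{Kr} M. Kreck, Surgery and duality, Ann. of Math. 149 (1999).

\bibitem{Li} H. Li, Topology of co-symplectic/co-K\"ahler manifolds, Asian J. Math. 12 (2008).

\bibitem{LO} G. Lupton and J. Oprea, Symplectic manifolds and formality, J. Pure Appl. Algebra 91 (1994).

\bibitem{Mc} D. McDuff, Examples of simply-connected symplectic non-K\"ahlerian manifolds, J. Differential Geom. 20 (1984).

\bibitem{Mi} A. Milivojevi\'c, On the realization of symplectic algebras and rational homotopy types by closed symplectic manifolds, arXiv:2011.02928.

\bibitem{Mo} J.-P. Mohsen, Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces, Ann. Fac. Sci. Toulouse 28 (2019); arXiv:1307.0837.

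\bibitem{Oz} B. Ozbagci, A note on contact surgery diagrams, Internat. J. Math. 16 (2005).

\bibitem{Se} P. Seidel, A long exact sequence for symplectic Floer cohomology, Topology 42 (2003).

\bibitem{Su} D. Sullivan, Infinitesimal computations in topology, Publ. Math. IH\'ES 47 (1977).

\bibitem{Th} W. P. Thurston, Some simple examples of symplectic manifolds, Proc. Amer. Math. Soc. 55 (1976).

\bibitem{Wa} C. T. C. Wall, Surgery on compact manifolds, Academic Press, 1970.

\bibitem{Wa2} C. T. C. Wall, Geometrical connectivity I, J. London Math. Soc. (2) 3 (1971).

\end{thebibliography}

\end{document}
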